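\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\dm}{\,d\mathfrak{m}}
\newcommand{\hn}{\hat\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Unique continuation for minimal hypersurfaces]{Unique continuation from a cylindrical singularity for minimal hypersurfaces in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a real analytic metric, a minimal hypersurface with multiplicity one contact of infinite order with a strictly stable, strictly minimizing cylindrical cone coincides with that cone. This answers a question of Sz\'ekelyhidi.
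\end{abstract}

\maketitle

This note establishes strong unique continuation for minimal hypersurfaces at a point whose tangent cone is singular along a subspace. Sz\'ekelyhidi \cite[Theorem 1.2]{Sz} obtained this property in Euclidean space, for cones singular along a line. He observed that it fails for smooth metrics, because of examples of Simon \cite{Si23}, and left open the case of real analytic metrics. We settle that case, for a singular subspace of any dimension, and identify the only obstruction in the smooth case.

Let $\C_0\subset\R^{m+1}$ be a non-flat area minimizing hypercone, smooth away from the origin, with unit normal $\nu$ and (necessarily connected) link $\Sigma$. Let $\lambda_1<0$ be the first eigenvalue of $-\Delta_\Sigma-|A_\Sigma|^2$, with eigenfunction $\varphi>0$. As in \cite{Sz}, we assume throughout that $\C_0$ is strictly stable, that is $\lambda_1>-(m-2)^2/4$, and strictly minimizing in the sense of Hardt and Simon. The Simons cone is an example. Put
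\[
\gamma=\frac{m-2}2-\sqrt{\frac{(m-2)^2}4+\lambda_1}\ \in\ \Big(0,\frac{m-2}2\Big).
\]
Strict minimality enters only through the following result \cite[Theorems 2.1 and 3.2]{HS}. Each component of $\R^{m+1}\setminus\C_0$ contains a smooth, properly embedded minimal hypersurface $S_\pm$ which meets every ray of that component once, transversally, and satisfies
\begin{equation}\label{eq:HS}
\dist(y,\C_0)\ge c|y|^{-\gamma}\quad\text{for }y\in S_\pm,\qquad c>0 .
\end{equation}

Fix $k\ge1$ and put $n=m+k$. We write $x=(y,z)\in\R^{m+1}\times\R^k$, $r=|x|$ and $\rho=|y|$. The cylinder $\C=\C_0\times\R^k$ is singular along the axis $\{\rho=0\}$, and $\C^*$ denotes its regular part. In all the statements, $g$ is a smooth metric near $0\in\R^{n+1}$ which equals the Euclidean metric $g_0$ at the point $0$. Moreover $V$ is a $g$-stationary integral $n$-varifold, with weight $\mu$, and one of its tangent cones at $0$ is $\C$ with multiplicity one. We say that $V$ has \emph{contact of infinite order} with a closed set $M$ if
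\begin{equation}\label{eq:contact}
\int_{B_t}\dist(x,M)^2\,d\mu=O(t^j)\quad\text{as }t\to0,\text{ for every }j .
\end{equation}

\begin{thm}\label{th:1}
If $g$ is real analytic and $V$ has contact of infinite order with $\C$, then $V=\C$ in a neighbourhood of the origin.
\end{thm}

For a smooth metric, the cone may solve the minimal surface equation to infinite order without solving it exactly. Nothing else can go wrong:

\begin{thm}\label{th:2}
Let $g$ be smooth and let $V$ have contact of infinite order with $\C$. Then $V=\C$ near the origin if and only if $\C^*$ is minimal for $g$ near the origin.
\end{thm}

Both results follow from a comparison between two minimal hypersurfaces, neither of which need be a cone. Call the coordinates \emph{adapted} if $g(\partial_y,\partial_z)=0$ along the axis. In adapted coordinates, we say that $M$ has an \emph{edge} modelled on $\C$ if, near $0$, it is the closure of
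\[
\{(y+\psi(y,z)\nu(y),\,z):\ (y,z)\in\C^*\},
\]
where $\psi$ is smooth and satisfies, for some $a\in(0,1]$ and all $i,l\ge0$,
\begin{equation}\label{eq:edge}
\nabla_y^i\partial_z^l\psi(y,z)=O(\rho^{1-i}),\qquad \nabla_y^i\psi(y,0)=O(\rho^{1+a-i}).
\end{equation}
The singular set may thus be curved, and the transverse cone may vary along it.

\begin{thm}\label{th:3}
Let $g$ be smooth, and let $M$ have an edge modelled on $\C$ and be minimal for $g$ away from the axis. If $V$ has contact of infinite order with $M$, then $V=M$ in a neighbourhood of the origin.
\end{thm}

In Euclidean space this applies, for instance, to the product of $\R^k$ with one of the hypersurfaces with an isolated singularity constructed in \cite{CHS}. No stability or minimizing property is required of $V$.

The obstacle is that $V$ need not be a graph over $M$ near the axis, so the linear theory does not apply directly. We cut off the graph in a tube around the axis whose width is a power of the distance between $V$ and $M$. A function which is subharmonic on every stationary varifold shows that the resulting error is superlinear in this distance, although only in a weak norm. A Carleman estimate in that norm then multiplies the order of contact by a fixed factor, at the cost of shrinking the ball slightly. The successive losses are summable.

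The idea of using the Hardt--Simon foliation to gain a power near the axis is due to Sz\'ekelyhidi \cite{Sz}. He combines it with a three annulus lemma based on the spectral decomposition of the exact cone. The Carleman estimate takes the place of that lemma. Its proof uses the conformal normalization of \cite{AKS} and a convexified weight, as in \cite{Ho}. Linear equations with cylindrical Hardy potentials are treated by frequency functions in \cite{FFT}, and contact of infinite order between a minimizing current and a smooth minimal submanifold in \cite{BD}.

We use both strictness assumptions on $\C_0$, and make no claim without them. The comparison of two hypersurfaces neither of which has an edge is also beyond the present argument.

\section{The equations}\label{sec:eq}

Until Section \ref{sec:last} we work under the hypotheses of Theorem \ref{th:3}, in a ball $B_{r_0}$ which will be shrunk finitely many times. Fix an exponent
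\begin{equation}\label{eq:kappa}
\gamma<\kappa<\frac{m-2}2 .
\end{equation}
The positive constants $c$ and $K$ may change from line to line. They may depend on $\C,g,M,V,\kappa$, but never on the parameters $R,\lambda,N$ introduced below.

We first straighten $M$. Extend the vector field $\psi\nu$ to a conical neighbourhood of $\C_0$ by nearest point projection in the variable $y$, and multiply it by a cutoff depending on $y/\rho$. Call the result $\xi$, and set $\Phi(y,z)=(y+\xi(y,z),z)$. By \eqref{eq:edge},
\[
\partial_y^i\xi=O(r^a\rho^{1-i}),\qquad \partial_y^i\partial_z^l\xi=O(\rho^{1-i}).
\]
So near $0$ the map $\Phi$ is bi-Lipschitz, is a diffeomorphism off the axis, satisfies $d\Phi=\mathrm{Id}+O(r^a)$, and takes $\C$ to $M$. The metric $G=\Phi^*g$ satisfies
\begin{gather}
\partial_y^i(G-g_0)=O(r^a\rho^{-i}),\qquad \partial_y^i\partial_z^lG=O(\rho^{-i}),\label{eq:G1}\\
G_{yz}=O(\rho),\qquad \partial G_{yz}=O(1),\qquad \partial G_{zz}=O(1).\label{eq:G2}
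\end{gather}
For \eqref{eq:G2} we have used that $g_{yz}\circ\Phi$ and $\partial_z\xi$ are $O(\rho)$ and have bounded first derivatives. Note that, after rescaling by $\rho$ near any point off the axis, $G-g_0$ is $O(r^a)$ in every $C^j$ norm.

From now on $V$ and $\mu$ are pulled back by $\Phi$. Then $V$ is $G$-stationary off the axis, $\C^*$ is $G$-minimal, and \eqref{eq:contact} holds with $\C$ in place of $M$. Balls are Euclidean, and $d$ denotes the Euclidean distance to $\C$. The monotonicity formula for $g$ gives $\mu(B_t(x))\le Kt^n$. By a covering argument,
\begin{equation}\label{eq:tube}
\mu\big(B_t\cap\{\rho\le\delta t\}\big)\le K\delta^mt^n\qquad(0<\delta\le1).
\end{equation}

Let $h$ and $h_0$ be the metrics induced on $\C^*$ by $G$ and $g_0$. The linearization at $\C^*$ of the minimal surface equation for $G$ is the Jacobi operator
\[
L=\Delta_h+q,\qquad q=|A_G|^2+\Ric_G(\nu_G,\nu_G).
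\]
The Euclidean potential $q_0$ depends only on $y$ and is homogeneous of degree $-2$. From \eqref{eq:G1},
\begin{equation}\label{eq:q}
|q-q_0|+\rho|\nabla_y(q-q_0)|\le Kr^a\rho^{-2},\qquad |\partial_zq|\le K\rho^{-2}.
\end{equation}
For $f\in C_c^\infty(\C^*)$, the Hardy inequality in $\rho$ gives
\[
\int\big(|\nabla f|_{h_0}^2-q_0f^2\big)\vol_{h_0}\ge\Big(\frac{(m-2)^2}4+\lambda_1\Big)\int\rho^{-2}f^2\vol_{h_0}.
\]
Since $q_0\le K\rho^{-2}$, the left side also controls $\int|\nabla f|^2$. For $r_0$ small we deduce
\begin{equation}\label{eq:stab}
\int\big(|\nabla f|_h^2-qf^2\big)\vol_h\ge c\int\big(|\nabla f|_h^2+\rho^{-2}f^2\big)\vol_h,
\qquad f\in C_c^\infty(\C^*\cap B_{r_0}).
\end{equation}

\section{Estimate of the distance}\label{sec:dist}

Put $\theta=d\,\rho^\kappa$. In this section we prove
\begin{equation}\label{eq:sup}
\theta(x)^2\le Kt^{-n}\int_{B_t(x)}\theta^2\,d\mu\qquad\text{for }x\in\spt V,\ B_t(x)\subset B_{r_0}.
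\end{equation}

Say that a $C^2$ function is \emph{$n$-convex} if its Hessian for $G$ has nonnegative trace on every hyperplane. Let $f>0$ have no critical point, and let $H(f)=\dv(\nabla f/|\nabla f|)$ be the mean curvature of its level sets. If $\Pi$ is a hyperplane and $e$ is the sine of its angle with the level set, then
\[
\tr_\Pi\nabla^2f\ge|\nabla f|H(f)-2e|\nabla^2f|,\qquad |\nabla^\Pi f|=e|\nabla f| .
\]
Minimizing in $e$ gives, for $p>1$,
\begin{equation}\label{eq:conv}
\frac{\tr_\Pi\nabla^2(f^p)}{pf^{p-1}}\ge|\nabla f|H(f)-\frac{f\,|\nabla^2f|^2}{(p-1)|\nabla f|^2}.
\end{equation}
We shall apply this to two functions of $y$, both homogeneous of degree $1+\kappa$. Rescaling by $\rho$, it is enough to check the inequalities at $\rho=1$, for a metric which is $O(r_0^a)$-close to $g_0$ in $C^2$ and makes $\C^*$ minimal.

The first function is defined near $\C_0$ by
\[
f_0\big(y+t\,|y|^{-\kappa}\varphi(y/|y|)\,\nu(y)\big)=t,\qquad y\in\C_0\setminus\{0\}.
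\]
It is smooth, has no critical point, and $|f_0|$ is comparable to $\theta$. The Euclidean Jacobi operator sends $\rho^{-\kappa}\varphi$ to
\[
\big(\kappa^2-(m-2)\kappa-\lambda_1\big)\rho^{-\kappa-2}\varphi,
\]
which is negative by \eqref{eq:kappa}. Hence, for some $\delta_0>0$, we have $H(|f_0|)\ge c|f_0|$ for $g_0$ on $\{\rho=1,\ 0<d\le\delta_0\}$. The difference between the functions $H(f_0)$ computed in the two metrics is $O(r_0^a)$ in $C^1$. It vanishes on $\C^*$, which is minimal for both, so it is $O(r_0^a|f_0|)$. Thus $H(|f_0|)\ge c|f_0|$ also holds for the rescaled $G$. By \eqref{eq:conv}, the function $|f_0|^p$ is $n$-convex on $\{d\le\delta_0\rho\}$ once $p$ is large.

The second function comes from the foliation. Let $\tau$ be the function on $\R^{m+1}\setminus\C_0$ which is homogeneous of degree one and equal to $1$ on $S_\pm$. By \eqref{eq:HS} we have $\tau^{1+\gamma}\le Kd\rho^\gamma$. Since $\kappa>\gamma$, it follows that $\tau^{1+\kappa}/|f_0|\to0$ as $d/\rho\to0$. Choose first $B$ large, then $\delta_1<\delta_0/4$ small, so that
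\[
B\tau^{1+\kappa}\ge4|f_0|\ \text{ if }\ \tfrac12\delta_0\le d/\rho\le\delta_0,
\qquad
B\tau^{1+\kappa}\le\tfrac14|f_0|\ \text{ if }\ d/\rho\le2\delta_1 .
\]
The part of $S_\pm$ where $d\ge\frac12\delta_1\rho$ lies in a smooth bounded domain of $S_\pm$. On this domain the first Dirichlet eigenvalue of the Jacobi operator is positive, because dilations induce a positive Jacobi field on all of $S_\pm$. We can therefore solve $(\Delta+|A|^2)\zeta=-1$ there.

Move $S_\pm$ by a small positive multiple of $\zeta\,\nabla\tau/|\nabla\tau|$. The result is still a radial graph, and its mean curvature is strictly positive. It defines on $\{d\ge\delta_1\rho\}$ a function $\tilde\tau$, homogeneous of degree one and as close to $\tau$ as we wish. Set $f_1=B\tilde\tau^{1+\kappa}$. Then $H(f_1)\ge c$ at $\rho=1$, first for $g_0$ and then for the rescaled $G$ if $r_0$ is small. So $f_1^p$ is $n$-convex on $\{d\ge\delta_1\rho\}$ for $p$ large. Fix $p\ge3$ which works for both functions.

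To glue them, take a smooth probability density $\varpi$ with mean $1$ and support in $(\frac12,2)$, and put
\[
F=\int\max\big(|f_0|^p,\,t f_1^p\big)\,\varpi(t)\,dt\qquad\text{on }\{\delta_1\le d/\rho\le\delta_0\}.
\]
This is a smooth, convex and nondecreasing function of $(|f_0|^p,f_1^p)$, so it is $n$-convex. It equals $|f_0|^p$ for $d/\rho\le2\delta_1$ and $f_1^p$ for $d/\rho\ge\frac12\delta_0$, and we extend it by these formulas. The function $F$ is then $n$-convex off the axis, homogeneous of degree $p(1+\kappa)>2$, and comparable to $\theta^p$.

In the original coordinates, $F\circ\Phi^{-1}$ is $C^2$ across the axis, since its derivatives of order at most two tend to zero there. Testing stationarity with its gradient times a nonnegative function shows that it is weakly subharmonic on $V$. For a nonnegative weakly subharmonic function on a stationary integral varifold, the value at a point of the support is at most $Kt^{-n}$ times the integral over the ball of radius $t$. This is the mean value inequality \cite{MS}, \cite[\S18]{Si83}; its proof is the same for a smooth metric, up to a factor $e^{Kt}$. Since $\Phi$ is bi-Lipschitz, we obtain
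\begin{equation}\label{eq:mean}
\theta(x)^p\le Kt^{-n}\int_{B_t(x)}\theta^p\,d\mu .
\end{equation}

It remains to lower the exponent. Let $x'$ maximize $(t-|x'-x|)^{n/2}\theta(x')$ on $\spt V\cap\overline{B_t(x)}$, and let $t'=\frac12(t-|x'-x|)$. We may suppose the maximum positive. Then $\theta\le2^{n/2}\theta(x')$ on $\spt V\cap B_{t'}(x')$, and \eqref{eq:mean} on this ball gives $t'^n\theta(x')^2\le K\int_{B_t(x)}\theta^2d\mu$. This proves \eqref{eq:sup}. In particular, by \eqref{eq:contact},
\begin{equation}\label{eq:flat}
\theta=O(r^j)\quad\text{on }\spt V,\text{ for every }j .
\end{equation}

\section{The Carleman estimate}\label{sec:carl}

Fix $\eta\in(0,\frac13)$; the constants may depend on it. We show that for $R$ small, $\lambda$ large and every $w\in C_c^\infty(\C^*\cap B_R)$,
\begin{equation}\label{eq:carl}
\int\Big(\frac Rr\Big)^{2(1-\eta)\lambda}w^2\,\frac{\vol_h}{r^n}
\le K\lambda\int\Big(\frac Rr\Big)^{2\lambda}(r\rho\,Lw)^2\,\frac{\vol_h}{r^n}.
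\end{equation}
The thresholds for $R$ and $\lambda$ are independent of each other. The factor $r\rho$, in place of the usual $r^2$, is what will allow us to cut off near the axis.

Put
\[
s=\log r,\quad \omega=|\nabla r|_h^2,\quad \hat h=\frac{\omega}{r^2}\,h,\quad X=\frac{r\nabla^hr}{\omega},\quad d\mathfrak m=\frac{\omega}{r^n}\vol_h .
\]
Then $X=\hn s$ is a unit vector field for $\hat h$. We compare it with the Euler field $x$, using the splitting $T\C^*=T\C_0\oplus\R^k$ and the connection of $h_0$. By \eqref{eq:G1} and \eqref{eq:G2}, the tensor $h^{-1}-h_0^{-1}$ is $O(r^a)$. Its $yy$ block has derivative $O(r^a/\rho)$, its $yz$ block is $O(\rho)$, and its $yz$ and $zz$ blocks have bounded derivative. Contracting with $r\,dr=y\cdot dy+z\cdot dz$, we find that $Z=r\nabla^hr-x$ satisfies
\begin{equation}\label{eq:Z}
|Z_y|\le Kr^a\rho,\qquad |Z|\le Kr^{1+a},\qquad|\nabla Z|\le Kr^a .
\end{equation}
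Hence $\omega=1+r^{-2}Z\cdot x$ satisfies $|\omega-1|+r|\nabla\omega|\le Kr^a$, and $X-x$ satisfies \eqref{eq:Z} too. With \eqref{eq:G1} this gives $\mathcal L_Xh=2h+O(r^a)$.

Set $W=r^2q/\omega-(n-2)^2/4$, and from now on take divergences with respect to $d\mathfrak m$. The preceding bounds and \eqref{eq:q} yield
\begin{equation}\label{eq:X}
|\mathcal L_X\hat h|_{\hat h}+|\dv X|\le Kr^a,\qquad |X\rho|\le K\rho,\qquad
|W|+r^{-a}|XW|\le K\frac{r^2}{\rho^2}.
\end{equation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(d\mathfrak m)$. Let $\mathcal H$ be the completion of $C_c^\infty(\C^*\cap B_{3R})$ for the norm
\[
\|v\|_1^2=\int\Big(|\hn v|^2+\frac{r^2}{\rho^2}v^2\Big)\dm ,
\]
where gradients are measured with $\hat h$. Applying \eqref{eq:stab} to $f=r^{1-n/2}v$, we get a constant $\Lambda$ such that
\begin{equation}\label{eq:coer}
\int\big(|\hn v|^2-Wv^2+\Lambda v^2\big)\dm\ge c\|v\|_1^2,\qquad v\in\mathcal H .
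\end{equation}

Let $D=\dv\hn$, so that $(r^2/\omega)\Delta_h=D+(n-2)X$. With primes denoting derivatives in $s$, define
\[
\sigma=(r/R)^a,\qquad b=\lambda\big(1-\tfrac\eta2\sigma\big),\qquad \beta'=b-\tfrac{n-2}2,\qquad\beta(\log R)=0 .
\]
On $B_{3R}$ we have $\lambda/2\le b\le\lambda$, and $b'=-c_0\lambda\sigma$ with $c_0=a\eta/2$. The conjugated operator is
\begin{equation}\label{eq:P}
P=e^{-\beta}\,\frac{r^2}{\omega}L\,e^{\beta}=\mathcal S+2bX+(b'+\beta'\dv X),\qquad \mathcal S=D+W+b^2 .
\end{equation}

Consider first a function $v\in\mathcal H$ supported in an annulus $\{r_1\le r\le r_2\}$, with $0<r_1<r_2<3R$, and such that $(D+W)v\in L^2$. For $Y=bX$ we have the Rellich identity
\begin{equation}\label{eq:rel}
\begin{split}
2\langle(D+W)v,Yv\rangle=\int\Big(&(\mathcal L_Y\hat h^{-1})(dv,dv)-(YW)v^2\\
&+\big(|\hn v|^2-Wv^2\big)\dv Y\Big)\dm .
\end{split}
\end{equation}
No further regularity at the axis is needed for this. Indeed, by \eqref{eq:coer}, $v$ minimizes on $\mathcal H$ the functional
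\[
f\longmapsto\int\big(|\hn f|^2-Wf^2+\Lambda f^2\big)\dm-2\langle(\Lambda-D-W)v,f\rangle .
\]
Cut off $Y$ in the variable $s$, outside a neighbourhood of the annulus. By \eqref{eq:X}, its flow is complete on $\C^*$ and distorts $\hat h$, $d\mathfrak m$ and $\rho$ boundedly, so it acts on $\mathcal H$. Compose $v$ with the flow. This curve is differentiable in $L^2$, with derivative $Yv$, which handles the last two terms of the functional. In the first two we change variables and differentiate the coefficients, by dominated convergence. The vanishing of the total derivative is \eqref{eq:rel}.

Now $(\mathcal L_Y\hat h^{-1})(dv,dv)=b(\mathcal L_X\hat h^{-1})(dv,dv)-2b'(Xv)^2$ and $\dv Y=b'+b\dv X$. Also
\[
\langle b^2v,2bXv\rangle=-\int(3b^2b'+b^3\dv X)v^2\dm .
\]
Put $I=\int\sigma v^2\dm$ and $E=\int\sigma(|\hn v|^2-Wv^2)\dm$. We use \eqref{eq:X} with $r^a=R^a\sigma$, and discard the nonnegative term in $(Xv)^2$:
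\begin{equation}\label{eq:comm}
\begin{split}
\langle\mathcal Sv,2bXv\rangle\ge{}& c_0\lambda\Big(3\int\sigma b^2v^2\dm-E\Big)\\
&-K\lambda R^a\int\sigma\Big(|\hn v|^2+\frac{r^2}{\rho^2}v^2+\lambda^2v^2\Big)\dm .
\end{split}
\end{equation}
An integration by parts shows that $\int\sigma vXv\dm=O(I)$. Therefore, pairing $\mathcal Sv$ with $\sigma v$,
\[
E=\int\sigma b^2v^2\dm+O\big(I+\|\mathcal Sv\|I^{1/2}\big).
\]
By \eqref{eq:coer} applied to $\sigma^{1/2}v$, the last integral in \eqref{eq:comm} is at most $K(|E|+\lambda^2I)$. It follows that
\[
\begin{split}
\langle\mathcal Sv,2bXv\rangle&\ge\big(\tfrac12c_0-KR^a\big)\lambda^3I-K\lambda I-K\lambda\|\mathcal Sv\|I^{1/2}\\
&\ge\tfrac14c_0\lambda^3I-\tfrac12\|\mathcal Sv\|^2
\end{split}
\]
for $R$ small and $\lambda$ large. Thus $\|\mathcal Sv+2bXv\|^2\ge\frac12c_0\lambda^3I$. The last term of $P$ in \eqref{eq:P} is $O(\lambda\sigma)$ and can be absorbed, which leaves
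\begin{equation}\label{eq:L2}
\lambda^3\|\sigma^{1/2}v\|^2\le K\|Pv\|^2 .
\end{equation}

We finally weaken the norm on the right. Let $v=e^{-\beta}w$, with $w$ as in \eqref{eq:carl}, and let $f=Pv$. By \eqref{eq:coer} there is $v_1\in\mathcal H$ with
\[
(D+W-\Lambda)v_1=f,\qquad\|v_1\|_1\le K\|(\rho/r)f\| .
\]
Take a cutoff $\zeta(s)$, compactly supported in $\{0<r<3R\}$ and equal to $1$ on the support of $v$, with $|\zeta'|+|\zeta''|\le K$. Since $\zeta f=f$, the term $f$ cancels in $P(v-\zeta v_1)$. What remains involves only $v_1$ and $Xv_1$, with coefficients $O(\lambda^2)$. So \eqref{eq:L2} applies to $v-\zeta v_1$, and $\|P(v-\zeta v_1)\|\le K\lambda^2\|v_1\|_1$. We obtain
\[
\|\sigma^{1/2}v\|^2\le K\lambda\,\|(\rho/r)Pv\|^2 .
\]
For $r\le R$ and $\lambda$ large we have $e^{-2\beta}\le(R/r)^{2\lambda}$ and $\sigma e^{-2\beta}\ge(R/r)^{2(1-\eta)\lambda}$. This proves \eqref{eq:carl}.

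\section{Proof of Theorem \ref{th:3}}\label{sec:proof}

Define $\alpha>0$ and $\eta\in(0,\frac13)$ by
\[
8\alpha=\min\Big\{1,\frac{m-2-2\kappa}{2+2\kappa}\Big\},\qquad(1-\eta)(1+3\alpha)=1+2\alpha .
\]
Let $\mathcal P(N,R)$ be the property
\[
\theta\le r^{1+\kappa}(r/R)^N\quad\text{on }\spt V\cap B_R .
\]
We claim that there are $N_0$ and $R_0$ such that, for $N\ge N_0$ and $R\le R_0$,
\begin{equation}\label{eq:step}
\mathcal P(N,R)\quad\Longrightarrow\quad\mathcal P\big((1+\alpha)N,\;Re^{-2/\sqrt N}\big).
\end{equation}

Assume $\mathcal P(N,R)$, and put
\[
\begin{gathered}
R_1=Re^{-1/\sqrt N},\qquad \varepsilon=(r/R)^N,\qquad\delta=\varepsilon^{1/(2+2\kappa)},\\
\ell=\rho/N,\qquad U=\varepsilon\,r^{1+\kappa}\rho^{-\kappa}.
\end{gathered}
\]
On $B_{R_1}$ we have $\varepsilon\le e^{-\sqrt N}$. Consider the connected set
\[
\Omega=\{x\in\C^*:\ r\le R_1,\ \rho\ge\tfrac12\delta r\}.
\]
For $x\in\Omega$, the ball $B_{4\ell}(x)$ lies in $B_R$, and $r,\rho,\varepsilon$ vary on it by bounded factors. On the part of $\spt V$ in this ball we therefore have $d\le KU(x)$, and
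\begin{equation}\label{eq:small}
U/\ell=N\varepsilon(r/\rho)^{1+\kappa}\le KN\varepsilon^{1/2}\le KNe^{-\sqrt N/2}.
\end{equation}

Rescale this ball by $\ell$. The metric is then $O(R_0^a)$-close to the Euclidean one, the mass of $V$ is bounded, and its support lies within $K/N$ of a hyperplane. Take $N_0$ large and $R_0$ small. By the compactness and constancy theorems \cite{Al}, the rescaled varifold is then as close as we wish, in the ball of radius $3$, to an integer multiple of this hyperplane. The integer is locally constant in $x\in\Omega$, hence constant. It equals $1$, because a sequence of dilations of $V$ converges to $\C$ with multiplicity one.

Allard's regularity theorem now shows that, in each $B_{2\ell}(x)$, the varifold is a smooth $G$-normal graph over $\C^*$, with small $C^3$ norm at scale $\ell$. These graphs fit together into one function $u$ on $\Omega$. Both $u$ and $0$ solve the minimal surface equation for $G$. The Schauder estimates, and the fact that this equation is $Lu$ plus a quadratic remainder, give
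\begin{equation}\label{eq:u}
|u|+\ell|\nabla u|+\ell^2|\nabla^2u|\le K\sup_{\spt V\cap B_{4\ell}(x)}d\le KU,
\qquad |Lu|\le K\ell^{-3}U^2 .
\end{equation}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
\[
w=\chi\Big(\frac{\rho}{\delta r}\Big)\,\chi\Big(2N\log\frac{R_1}r\Big)\,u .
\]
The $j$-th derivatives of the cutoffs are $O(\ell^{-j})$. By \eqref{eq:small} and \eqref{eq:u},
\[
r\rho|Lw|\le KN^3\,r\varepsilon\Big(\frac r\rho\Big)^{1+\kappa}
\Big(\varepsilon^{1/2}+\mathbf 1_{\{\rho\le2\delta r\}}+\mathbf 1_{\{r\ge R_1e^{-1/N}\}}\Big).
\]
By \eqref{eq:kappa}, the function $\rho^{-2-2\kappa}$ is integrable on the link of $\C$, and its integral over $\{\rho\le2\delta\}$ is at most $K\delta^{m-2-2\kappa}\le K\varepsilon^{8\alpha}$. Take $\lambda=(1+3\alpha)N$. Since $\varepsilon\le(r/R_1)^N$, we get
\[
\begin{split}
\int\Big(\frac{R_1}r\Big)^{2\lambda}(r\rho\,Lw)^2\frac{\vol_h}{r^n}
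&\le KN^6\int_0^{R_1}\Big(\frac{R_1}r\Big)^{2\lambda}\big(\varepsilon^{2+8\alpha}+\mathbf 1_{\{r\ge R_1e^{-1/N}\}}\big)\,r\,dr\\
&\le KN^6R_1^2 .
\end{split}
\]
Apply \eqref{eq:carl}, with radius $R_1$, to $\chi(r/t)w$, and let $t\to0$ with $N$ fixed. The terms involving derivatives of the new cutoff tend to zero. Indeed, $\rho$ is bounded below by a power of $r$ on the support of $w$, so $u$ and $\nabla u$ vanish there to infinite order by \eqref{eq:flat} and \eqref{eq:u}. Hence
\begin{equation}\label{eq:w}
\int\Big(\frac{R_1}r\Big)^{2(1+2\alpha)N}w^2\,\frac{\vol_h}{r^n}\le KN^7R_1^2 .
\end{equation}

We return to $V$. Let $t\le R_1e^{-2/N}$. By \eqref{eq:small}, the part of $\spt V\cap B_t$ where $\rho\ge3\delta r$ lies in the graph, over points of $B_{te^{1/N}}$ at which $u=w$. There $\theta\le Kt^\kappa|w|$, and we use \eqref{eq:w}. On the remaining part we use $\mathcal P(N,R)$ and \eqref{eq:tube}. Since $\delta^m\le\varepsilon$, we find, for $\alpha N\ge1$,
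\[
\begin{split}
\int_{B_t}\theta^2d\mu&\le KN^7R_1^2\,t^{n+2\kappa}\Big(\frac t{R_1}\Big)^{2(1+2\alpha)N}+Kt^{n+2+2\kappa}\Big(\frac t{R_1}\Big)^{3N}\\
&\le KN^7\,t^{n+2+2\kappa}\Big(\frac t{R_1}\Big)^{2(1+\alpha)N}.
\end{split}
\]
Let $R_2=R_1e^{-1/\sqrt N}$ and $x\in\spt V\cap B_{R_2}$, $x\ne0$. We apply \eqref{eq:sup} on $B_{r/N}(x)$, and the last inequality with $t=(1+1/N)r$:
\[
\begin{split}
\theta(x)&\le KN^{(n+7)/2}\,r^{1+\kappa}\Big(\frac r{R_1}\Big)^{(1+\alpha)N}\\
&\le KN^{(n+7)/2}e^{-\sqrt N}\,r^{1+\kappa}\Big(\frac r{R_2}\Big)^{(1+\alpha)N}.
\end{split}
\]
The factor $KN^{(n+7)/2}e^{-\sqrt N}$ is at most $1$ if $N_0$ is large. This proves \eqref{eq:step}.

By \eqref{eq:flat}, the property $\mathcal P(N_0,R)$ holds for some $R\le R_0$. We iterate \eqref{eq:step}. The orders $N_j=(1+\alpha)^jN_0$ tend to infinity, while the radii decrease to
\[
R_\infty=R\exp\Big(-2\sum_{j\ge0}N_j^{-1/2}\Big)>0 .
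\]
Therefore $\theta=0$ on $\spt V\cap B_{R_\infty}$, which means that this set is contained in $\C$. The axis carries no mass by \eqref{eq:tube}. By the constancy theorem $V$ is a multiple of $\C$ in this ball, and the multiple is $1$ by the hypothesis on the tangent cone. Applying $\Phi$ gives $V=M$ near the origin.

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}\label{sec:last}

In Theorem \ref{th:2}, the minimality of $\C^*$ is clearly necessary. Conversely, suppose that $\C^*$ is minimal, and pull everything back by
\[
(y,z)\longmapsto\big(y,\ z-(g_{zz}^{-1}g_{zy})(0,z)\,y\big).
\]
This local diffeomorphism is tangent to the identity at $0$ and preserves $\C$, so it preserves the hypotheses. The new coordinates are adapted. Theorem \ref{th:3}, with $\psi=0$, gives $V=\C$ near the origin.

For Theorem \ref{th:1}, it now suffices to show that $\C^*$ is minimal. If $x\in\spt V$, the monotonicity formula on $B_{d(x)/2}(x)$ gives $d(x)^{n+2}\le K\int_{B_{2|x|}}d^2\,d\mu$. So $d=O(r^j)$ on $\spt V$ for every $j$. All tangent cones of $V$ at $0$ are thus supported in $\C$, and are multiples of $\C$ by the constancy theorem. They have the same density, so they all equal $\C$. In other words the varifolds $t^{-1}V$, which are stationary for the metrics $g^t_{ij}(x)=g_{ij}(tx)$, converge to $\C$ as $t\to0$.

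Fix $x\in\C^*$ in a ball centred at $0$ on which $g$ is analytic. By Allard's theorem, for small $t$, the varifold $t^{-1}V$ is a graph over a fixed neighbourhood of $x$ in $\C^*$. The graph functions are bounded in $C^3$ and are $O(t^j)$ in $C^0$ for every $j$. By interpolation they are $O(t^j)$ in $C^2$ for every $j$. Since the graphs are minimal, the mean curvature $H(t)$ of $\C^*$ at $x$, in the metric $g^t$, vanishes to infinite order at $t=0$.

Now $H(t)$ is an analytic function of $g(tx)$ and $t\,\partial g(tx)$, because the $2$-jet of $\C^*$ at $x$ does not depend on $t$. So $H$ is analytic on a neighbourhood of $[0,1]$, and therefore vanishes identically. The equality $H(1)=0$ says that $\C^*$ is minimal for $g$ at $x$. This proves Theorem \ref{th:1}.

\begin{rem}[Area minimizing currents]
For an area minimizing integral current of codimension one, without boundary near $0$, the hypothesis on the tangent cone can be dropped. The conclusion is then that the current is an integer multiple of the model near $0$. Indeed, it decomposes without cancellation into a locally finite sum of minimizing boundaries \cite[\S\S27, 37]{Si83}. By \eqref{eq:contact}, each boundary passing through $0$ has a tangent cone which is a nonzero boundary supported in $\C$. This cone is $\C$ with multiplicity one, so the theorems apply to each term.
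\end{rem}

\end{document}
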